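\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\Ff{\mathbb{F}}
\def\pp{\mathfrak{p}}
\def\qq{\mathfrak{q}}
\def\cA{\mathcal{A}}
\def\cG{\mathcal{G}}
\def\cP{\mathcal{P}}
\def\cO{\mathcal{O}}
\def\ord{{\rm ord}}

\newtheorem{theo}{Theorem}
\newtheorem{coro}{Corollary}
\newtheorem{lemm}{Lemma}

\begin{document}

\begin{center}
{\LARGE\bf Wieferich primes for points on Jacobians: A density bound}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We give rational points on abelian varieties which have infinitely many non-Wieferich primes, without assuming the $abc$ conjecture. Fix an algebraic number $z\neq 0,1$ and let $\ell$ be an odd prime. For a point with $w^\ell=z$ on the curve $v^2=1-w^\ell$, regarded as a point of the Jacobian, we prove that the Wieferich primes have upper density $O(\ell^{-1/2+\varepsilon})$. As a consequence the same bound holds over $\Q$ for the point $(1,2)$ on $y^2=x^\ell+3$, and for points on twisted Fermat curves.
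\end{abstract}

\section{Introduction}
The congruence $2^{p-1}\equiv 1\pmod{p^2}$ owes its name to Wieferich's work on Fermat's last theorem. It has an analogue for a point on any commutative algebraic group. One expects it to hold very rarely, but it is already difficult to show that it fails infinitely often. This article deals with that problem for abelian varieties.

Let $J$ be an abelian variety over a number field $L$ and let $D\in J(L)$. For an unramified prime $\pp$ of good reduction, let $n_\pp$ be the order of $J(\cO_L/\pp)$. The point $n_\pp D$ reduces to zero modulo $\pp$. We call a rational prime $p$ a \emph{Wieferich prime for $D$} if
\begin{equation}
\label{wief}
n_\pp D\equiv 0\pmod{\pp^2}
\end{equation}
for at least one $\pp$ above $p$. Finitely many bad primes are always ignored. If $D$ is torsion, then every prime is Wieferich. The question whether a point of infinite order has infinitely many non-Wieferich primes goes back to Silverman \cite{sil}. Katz \cite{katz} has formulated much finer conjectures on the distribution of $n_\pp D$ modulo $\pp^2$.

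For an odd prime $\ell$, consider the curve of genus $(\ell-1)/2$
$$
C_\ell:\quad v^2=1-w^\ell .
$$
We write $\infty$ for its point at infinity and $J_\ell$ for its Jacobian. Densities are natural densities in the set of all primes.

\begin{theo}
\label{main}
Let $z\neq 0,1$ be an algebraic number and let $\varepsilon>0$. There is a constant $c(z,\varepsilon)$ with the following property. Let $\ell$ be an odd prime, $L$ a number field, and $P=(w,v)\in C_\ell(L)$ a point with $w^\ell=z$. Then the Wieferich primes for $P-\infty\in J_\ell(L)$ have upper density at most
$$
c(z,\varepsilon)\,\ell^{-1/2+\varepsilon}.
$$
In particular, for every sufficiently large $\ell$, the non-Wieferich primes for $P-\infty$ have positive lower density.
\end{theo}

The two excluded values of $z$ give torsion points, so they have to be excluded. The constant $c(z,\varepsilon)$ is effectively computable, though we have not computed it. Twisting gives examples over $\Q$.

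\begin{coro}
\label{hyp}
Let $b\geq 2$ be an integer. The Wieferich primes for the rational point $(1,b)-\infty$ on the Jacobian of $y^2=x^\ell+b^2-1$ have upper density $O_{b,\varepsilon}(\ell^{-1/2+\varepsilon})$.
\end{coro}

For all large $\ell$, this answers Silverman's question for these points. The published results for abelian varieties that we know of are conditional. Silverman \cite{sil} deduced the infinitude of non-Wieferich primes from the $abc$ conjecture for elliptic curves with $j=0$ or $1728$. For later work in this direction see \cite{vol,km,bha}.

\begin{coro}
\label{fermat}
Let $b_1,b_2$ be nonzero integers with $b_1\neq\pm b_2$. Let $H$ be the divisor at infinity of the curve $b_1x^\ell+b_2y^\ell=b_1+b_2$. The Wieferich primes for the rational point $\ell\cdot(1,1)-H$ on its Jacobian have upper density $O_{b_1,b_2,\varepsilon}(\ell^{-1/2+\varepsilon})$.
\end{coro}

For tori, unconditional results have appeared very recently. Bachmann \cite{bac} proved that there are infinitely many non-Wieferich primes to the base $2$, and in \cite{third} this is strengthened to more than one third of the primes. Nishibuchi \cite{nis} obtained a lower density above $0.0407$ for the primes which are not Wall--Sun--Sun primes. These are the results closest to Theorem \ref{main}. They concern the numbers $2$ and $(1+\sqrt5)/2$, and they are not used below. Theorem \ref{main} covers infinite families of points on abelian varieties, and the proportion of non-Wieferich primes that it gives tends to $1$ with a power saving.

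The tools are collected in \S\ref{method}. A lift of Frobenius, used in the manner of Dwork \cite{dwo} and Coleman \cite{col}, turns \eqref{wief} into congruences between truncations of a hypergeometric series. Siegel's method of auxiliary polynomials \cite{sie} then produces nonzero integers of small size which are divisible by the primes satisfying these congruences. In \S\ref{proofs} we deduce Theorem \ref{main} and its two corollaries.

\section{Frobenius congruences and Siegel's method}
\label{method}
Throughout, $z\neq0,1$ is a fixed algebraic number and $F=\Q(z)$. We put $(y)_u=y(y+1)\cdots(y+u-1)$. Recall that $(y)_u/u!\in\Z_p$ for $y\in\Z_p$. Consequently
\begin{equation}
\label{poch}
N^{2u}\,\frac{(y)_u}{u!}\in\Z\qquad\text{if } N\in\Z \text{ is positive and } Ny\in\Z .
\end{equation}
We also use the partial fraction expansion
\begin{equation}
\label{pf}
\frac{(u-1)!}{(y)_u}=\sum_{i=0}^{u-1}\binom{u-1}{i}\frac{(-1)^i}{y+i},\qquad u\geq 1.
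\end{equation}

\subsection{Central binomial sums}
For $u,T\geq1$ define
$$
t_u=\frac{(u-1)!}{(\frac12)_u\,z^u}=\frac{(4/z)^u}{u\binom{2u}{u}},\qquad S_T=t_1+\dots+t_T .
$$
For any $\lambda$, the quantities $y_u(\lambda)=(S_u-\lambda)/t_u$ satisfy
$$
y_{u+1}(\lambda)=f_u(y_u(\lambda)),\qquad\text{where}\quad f_X(Y)=z\,\frac{X+\frac12}{X}\,Y+1 .
$$
It is important that this recurrence does not involve $\lambda$.

Fix an integer $r\geq3$. For $1\leq j\leq r$ define $A_j,B_j\in F(X)$ by
$$
A_jY+B_j=f_{jX+j-1}\circ\dots\circ f_{jX+1}\circ f_{jX}(Y).
$$
In particular
$$
A_j=z^j\prod_{i=0}^{j-1}\frac{jX+i+\frac12}{jX+i}.
$$
Consider the rational map and the points
\begin{align*}
\sigma(X,Y_1,\dots,Y_r)&=(X+1,\ A_1Y_1+B_1,\ \dots,\ A_rY_r+B_r),\\
\xi_T(\lambda)&=(T,\ y_T(\lambda),\ y_{2T}(\lambda),\ \dots,\ y_{rT}(\lambda)).
\end{align*}
By construction,
\begin{equation}
\label{orbit}
\sigma(\xi_T(\lambda))=\xi_{T+1}(\lambda).
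\end{equation}
The next lemma is proved by arguments familiar from the theory of summation in finite terms \cite{karr}. For $e\in\Z^r$ we write $A^e=A_1^{e_1}\cdots A_r^{e_r}$.

\begin{lemm}
\label{norat}
{\rm (i)} If $e\neq0$, the equation $q(X+1)=A^eq(X)$ has no nonzero solution in $F(X)$.

{\rm (ii)} For each $j$, the equation $q(X+1)=A_jq(X)+B_j$ has no solution in $F(X)$.
\end{lemm}

\begin{proof}
(i) The orders of $q(X+1)/q(X)$ at the points of any class modulo $\Z$ add up to zero. Let $j$ be the largest index with $e_j\neq0$. In the class of $-1/(2j)$, the function $A_j$ has one simple zero and no pole. The functions $A_i$ with $i<j$ have no zero or pole in this class. Hence the orders of $A^e$ on it add up to $e_j\neq 0$.

(ii) Let $\mathcal L$ be the operator $(\mathcal Lg)(X)=f_{X-1}(g(X-1))$ on $F(X)$. A function $q$ solves the equation if and only if $g(X)=q(X/j)$ is fixed by $\mathcal L^j$. By (i), $\mathcal L^j$ has at most one fixed point. If $g$ is fixed by $\mathcal L^j$, then so is $\mathcal Lg$, and hence $\mathcal Lg=g$. This reads
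\begin{equation}
\label{gosper}
X\,\bigl(g(X+1)-1\bigr)=z\,(X+\tfrac12)\,g(X).
\end{equation}
Suppose that $g$ has poles in some class modulo $\Z$. Let $x_0$ be the leftmost and $x_1$ the rightmost of them. The right side of \eqref{gosper} is regular at $x_0-1$, so $x_0=1$. The left side is regular at $x_1$, so $x_1=-\frac12$. These two numbers lie in different classes, a contradiction. Thus $g$ is a polynomial. If its degree is positive, the leading coefficients in \eqref{gosper} give $z=1$. If it is constant, then $X=0$ gives $g=0$, which is not a solution.
\end{proof}

The following zero estimate plays the role of Shidlovsky's lemma in the theory of $E$-functions.

\begin{lemm}
\label{zero}
Let $R\in F[X,Y_1,\dots,Y_r]$ be nonzero, of degree less than $n$ in $X$ and of total degree at most $d$ in the $Y_j$. Put $m=\binom{d+r}{r}$. There are $U_0,\dots,U_{m-1}\in F[X]$ such that
$$
\Delta=\sum_{h=0}^{m-1}U_h\cdot(R\circ\sigma^h)
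$$
is a nonzero polynomial in $X$ alone, of degree at most $mn+O_{r,d}(1)$.
\end{lemm}

\begin{proof}
Let $W$ be the $F(X)$-vector space spanned by the $R\circ\sigma^h$, $h\geq0$. It is stable under composition with $\sigma$, and its dimension $\rho$ is at most $m$. We first show that $1\in W$.

Order the monomials in the $Y_j$ by total degree and then lexicographically. Choose a monic $Q\in W$ whose leading monomial $Y^e$ is as small as possible. The leading term of $Q\circ\sigma$ is $A^eY^e$, so minimality gives
\begin{equation}
\label{eigen}
Q\circ\sigma=A^eQ .
\end{equation}
Let $Y^{e'}\neq Y^e$ have the same total degree as $Y^e$. By \eqref{eigen}, its coefficient $q$ in $Q$ satisfies $q(X+1)=A^{e-e'}q(X)$, so $q=0$ by Lemma \ref{norat}(i). Now suppose that $e_j>0$ for some $j$, and let $q$ be the coefficient of $Y^e/Y_j$ in $Q$. Then \eqref{eigen} gives
$$
q(X+1)+e_jB_j=A_jq(X).
$$
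The function $-q/e_j$ contradicts Lemma \ref{norat}(ii). Therefore $e=0$ and $Q=1$.

The functions $R\circ\sigma^h$ with $0\leq h<\rho$ form a basis of $W$. Multiply them by $\prod_{j=1}^r\prod_{i=0}^{jm-1}(jX+i)^d$. We obtain polynomials $R_0,\dots,R_{\rho-1}$ of degree at most $n+O_{r,d}(1)$ in $X$. Let $\Delta$ be a nonzero $\rho\times\rho$ minor of the matrix of their coefficients with respect to the monomials in the $Y_j$. Since $1\in W$, Cramer's rule expresses $\Delta$ as a combination of the $R_h$ with coefficients in $F[X]$.
\end{proof}

\subsection{A lift of Frobenius}
Let $O=(0,1)\in C_\ell$. The divisor of $v-1$ is $\ell(O-\infty)$, so $O-\infty$ is torsion. Put
$$
Z=w^\ell,\qquad s=\frac{1-v}{1+v},\qquad
\omega_k=w^k\,\frac{ds}{s}=w^k\,\frac{dZ}{Zv}=\ell\, w^{k-1}\frac{dw}{v}.
$$
For $p\nmid 2\ell$, the $\omega_k$ with $0<k<\ell/2$ form a basis of the regular differentials of $C_\ell$ over $\Z_p$. We write $I_k(P)=\int_O^P\omega_k$ for the Coleman integral.

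We use the following properties of this integral, see \cite{col,bbk}. It is linear in the differential, additive in the endpoints and Galois equivariant. Inside a residue disc it is given by termwise integration. It satisfies the fundamental theorem of calculus for overconvergent functions, and the change of variables formula for overconvergent maps. Finally, $I_k(P)$ is the pairing of $\omega_k$ with the $p$-adic logarithm of $P-O\in J_\ell$, which equals the logarithm of $P-\infty$.

Computing such integrals by reducing a Frobenius pullback in cohomology is the method of \cite{bbk}. With a suitable lift, the result modulo $p^2$ has a closed form. The Fermat quotient which appears in it is of the kind familiar from Buium's differential characters \cite{bui}.

\begin{theo}
\label{frob}
Let $p>4\ell$, and let $E$ be a finite unramified extension of $\Q_p$ with Frobenius automorphism $\tau$. Let $P=(w,v)\in C_\ell(E)$, where $w,v$ are units and $w^\ell=z$. Suppose that
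$$
pk=\ell T+k',\qquad 0<k,k'<\ell/2,
$$
with $k,k',T$ integers. Then there is $M\in\Z_p$ such that, with $s=s(P)$,
$$
\tau(I_k(P))-pM\,I_{k'}(P)\equiv p\,w^{pk}\Bigl(v\,S_T-\frac{s^p-\tau(s)}{p\,s^p}\Bigr)\pmod{p^2\cO_E}.
$$
\end{theo}

\begin{proof}
Note that $1\leq T<p/2$. Since $v^2=1-Z$, we can write
$$
G=\tfrac12\bigl((1+v)^p+(1-v)^p\bigr)=1+p\,V(Z),
$$
where $V\in\Z[Z]$ has degree $(p-1)/2$. Define
$$
\phi^*w=w^p\,G^{-2/\ell},\qquad \phi^*v=\frac{(1+v)^p-(1-v)^p}{2G},
$$
the powers of $G$ being expanded by the binomial series. We have $1-(\phi^*v)^2=Z^pG^{-2}=(\phi^*w)^\ell$. Thus $\phi$ is an overconvergent lift of Frobenius on the affine curve, defined over $\Z_p$. It fixes $O$, and $\phi^*s=s^p$. Hence
\begin{equation}
\label{pull}
\frac1p\,\phi^*\omega_k=\sum_{\nu\geq0}\binom{-2k/\ell}{\nu}\,p^\nu\,V(Z)^\nu Z^T\,\omega_{k'} .
\end{equation}

Put $\alpha=k'/\ell$. Differentiation gives
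$$
d(w^{k'}Z^iv)=\bigl((\alpha+i)Z^i-(\alpha+i+\tfrac12)Z^{i+1}\bigr)\,\omega_{k'} .
$$
By induction, for $n\geq1$,
\begin{equation}
\label{red}
Z^n\omega_{k'}=\alpha\,c_{n,0}\,\omega_{k'}-d\Bigl(w^{k'}v\sum_{i=0}^{n-1}c_{n,i}Z^i\Bigr),\qquad
c_{n,i}=\frac{(\alpha+i+1)_{n-i-1}}{(\alpha+i+\frac12)_{n-i}} .
\end{equation}
The numerator of $c_{n,i}$ is divisible by $(n-i-1)!$ in $\Z_p$. So \eqref{pf} gives
$$
\ord_p(c_{n,i})\geq-\max_{0\leq j<n}\ord_p(\alpha+j+\tfrac12).
$$
Moreover
\begin{equation}
\label{numer}
2\ell\,(\alpha+j+\tfrac12)=2pk+\ell\,(2j-2T+1).
\end{equation}

The term of index $\nu$ in \eqref{pull} involves only exponents $n\leq T+\nu(p-1)/2$. If $\nu\leq1$, then $2j-2T+1$ is an odd integer of absolute value less than $p$. So \eqref{numer} is prime to $p$, and the $c_{n,i}$ lie in $\Z_p$. If $\nu\geq2$, then \eqref{numer} is a positive integer smaller than $(\nu+1)\ell p$. As $p>4\ell$, it is smaller than $p^{\lfloor\nu/2\rfloor+1}$, and so $\ord_p(p^\nu c_{n,i})\geq\nu/2$.

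We may therefore apply \eqref{red} termwise in \eqref{pull}. We get
$$
\phi^*\omega_k=p\,(M\omega_{k'}+dg),
$$
where $M\in\Z_p$ and $g$ is an overconvergent function with coefficients in $\Z_p$ which vanishes at $O$. Only the term $\nu=0$ contributes to $g$ modulo $p$. Since $\alpha\equiv-T\pmod p$, for $1\leq u\leq T$ we have
$$
c_{T,T-u}\equiv\frac{(1-u)_{u-1}}{(\frac12-u)_u}=-\frac{(u-1)!}{(\frac12)_u}\pmod p .
$$
Thus $g(P)\equiv w^{pk}vS_T\pmod p$. Integrating from $O$ to $P$, we find
\begin{equation}
\label{one}
I_k(\phi(P))\equiv pM\,I_{k'}(P)+p\,w^{pk}v\,S_T\pmod{p^2\cO_E}.
\end{equation}

The points $\phi(P)$ and $\tau(P)$ are congruent modulo $p$. Because $w$ is a unit, $s$ is a unit and serves as a coordinate on their residue disc. The expansion of $\omega_k=w^kds/s$ in this coordinate has integral coefficients. The two points have coordinates $s^p$ and $\tau(s)$, so termwise integration gives
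\begin{equation}
\label{two}
I_k(\phi(P))-\tau(I_k(P))\equiv w^{pk}\,\frac{s^p-\tau(s)}{s^p}\pmod{p^2\cO_E}.
\end{equation}
The theorem follows from \eqref{one} and \eqref{two}.
\end{proof}

As a check, take $\ell=3$ and the torsion point $(-2,3)$, for which $z=-8$ and $s=-\frac12$. For $p\equiv1\pmod 3$ the theorem gives $3S_{(p-1)/3}\equiv(1-2^{p-1})/p\pmod p$. For $p=13$ and $p=19$ both sides are indeed congruent to $-3$.

Now let $L$ and $P$ be as in Theorem \ref{main}, and consider the following condition on a prime $p$:
\begin{equation}
\label{star}
N(P-\infty)\equiv0\pmod{\pp^2}\quad\text{for some }\pp\mid p\text{ and some integer }N\text{ prime to }p .
\end{equation}
Let $\cA$ be the set of integers $a$ with $1\leq a<\ell/(2r)$. For $a\in\cA$, let $\cP_a$ be the set of primes $p$ with the following property. There are an integer $T$ and a prime $\qq\mid p$ of $F$, at which $z$ is a unit, such that
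\begin{equation}
\label{Pa}
1\leq T<\frac p{2r},\qquad p\mid \ell T+a,\qquad S_T\equiv S_{2T}\equiv\dots\equiv S_{rT}\pmod\qq .
\end{equation}
These congruences make sense, because $t_u$ is a unit at $\qq$ for $u<p/2$.

\begin{coro}
\label{crit}
With finitely many exceptions, a prime $p$ satisfying \eqref{star} lies in $\cP_a$ whenever $a,k\in\cA$ and $pk\equiv a\pmod\ell$.
\end{coro}

\begin{proof}
We may assume that $p>4\ell$, that $p$ is unramified in $L$, and that $w,v$ are units at $\pp$. The logarithm maps the kernel of reduction modulo $\pp^2$ into $p^2$ times the integral Lie algebra. Hence \eqref{star} implies that $I_i(P)\equiv0\pmod{\pp^2}$ for $0<i<\ell/2$.

Write $pk=\ell T+a$. Then $1\leq T<p/(2r)$. For $1\leq j\leq r$, apply Theorem \ref{frob} over $L_\pp$ to the equation $p\cdot jk=\ell\cdot jT+ja$. It gives
$$
S_{jT}\equiv\frac{s^p-\tau(s)}{p\,v\,s^p}\pmod\pp ,
$$
and the right side does not depend on $j$.
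\end{proof}

\subsection{The auxiliary polynomial}
The size of an algebraic number will mean the largest absolute value of its conjugates. We use Siegel's lemma \cite{sie} in the following form. Consider $N_1$ homogeneous linear equations in $N_2\geq2N_1$ unknowns, whose coefficients lie in $\cO_F$ and have size at most $B\geq1$. They have a nonzero solution in $\cO_F$ of size at most $c_F(c_FN_2B)^{N_1/(N_2-N_1)}$, where $c_F$ depends only on $F$.

\begin{theo}
\label{aux}
Let $\ell$ be sufficiently large in terms of $r$. For every sufficiently large integer $x$ there is a set $\cG\subset\cA$ with $|\cG|\geq|\cA|/2$ such that
$$
\sum_{p\in\cP_a,\ p\leq x}\log p\ \ll\ \ell^{-1/2+2/r}\,x\qquad\text{for all }a\in\cG .
$$
The implied constant depends only on $z$ and $r$.
\end{theo}

\begin{proof}
All implied constants below depend only on $z$ and $r$, while $x$ is taken large in terms of $z$, $r$ and $\ell$. Let $d$ be the largest integer with $\binom{d+r}{r}\leq\ell/(16r)$, and put
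$$
m=\binom{d+r}{r},\qquad n=\lceil x\ell^{-1/2}\rceil .
$$
Then $d\asymp\ell^{1/r}$ and $m\asymp\ell$.

\emph{Construction.} We look for a nonzero polynomial
$$
R=\sum_{0\leq i<n}\ \sum_{e_1+\dots+e_r\leq d}\rho_{i,e}\binom Xi Y^e,\qquad \rho_{i,e}\in\cO_F,
$$
such that
\begin{equation}
\label{vanish}
R(\xi_T(\lambda))=0\quad\text{identically in }\lambda,\qquad 1\leq T\leq x .
\end{equation}
The coordinates of $\xi_T(\lambda)$ have degree at most one in $\lambda$. So \eqref{vanish} is a system of $(d+1)x$ linear equations in $mn$ unknowns. The ratio of these two numbers is $\ll d\ell^{-1/2}$. It is at most $\frac12$ for large $\ell$, because $r\geq3$.

Choose a positive integer $b$ such that $bz/4$ and $4b/z$ are algebraic integers. By \eqref{pf} with $y=u+1$, the integer $u\binom{2u}u$ divides ${\rm lcm}(1,\dots,2u)$. Hence, for $u\leq rx$, the numbers $1/t_u$ and $S_u/t_u$ have the common denominator
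$$
b^{2rx}\,{\rm lcm}(1,\dots,2rx)=e^{O(x)},
$$
and they have size $e^{O(x)}$. Also $\binom Ti\leq2^x$. After clearing denominators, the coefficients of the system are algebraic integers of size $e^{O(dx)}$. Siegel's lemma gives a solution $R\neq0$ whose coefficients $\rho_{i,e}$ have size
\begin{equation}
\label{height}
\exp O(d\ell^{-1/2}\cdot dx)=\exp O(d^2n).
\end{equation}

\emph{Nonvanishing.} For $a\in\cA$ put $\eta_a=(-a/\ell,0,\dots,0)$. All iterates $\sigma^h(\eta_a)$ are defined, since $ja/\ell\notin\Z$ for $1\leq j\leq r$. Let $\cG$ be the set of $a\in\cA$ such that $R(\sigma^h(\eta_a))\neq0$ for some $h$ with $0\leq h\leq2n$.

Let $\Delta$ be the polynomial of Lemma \ref{zero}. For large $x$ we have $n\geq m$ and $\deg\Delta\leq2mn$. If $a\notin\cG$, we evaluate the identity of Lemma \ref{zero} at $\sigma^h(\eta_a)$ and obtain
$$
\Delta(h-a/\ell)=0,\qquad 0\leq h<n .
$$
Different values of $a$ give disjoint sets of zeros. Therefore
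$$
|\cA\setminus\cG|\leq2m\leq\frac{\ell}{8r}\leq\frac{|\cA|}2 .
$$
From now on we fix $a\in\cG$ and $h\leq2n$ such that $\gamma=R(\sigma^h(\eta_a))$ is not zero.

\emph{Divisibility.} Let $p\in\cP_a$ with $4rn<p\leq x$, and let $T$ and $\qq$ be as in \eqref{Pa}. Take $\lambda=S_T$. Then \eqref{Pa} implies
$$
\xi_T(\lambda)\equiv\eta_a\pmod\qq .
$$
The formulas for $\sigma^h$ involve division only by $2$ and by the $jX+i$ with $1\leq j\leq r$ and $0\leq i<jh$. At $X=T$ these are positive integers smaller than $r(T+h)<p$, so they are units at $\qq$. Using \eqref{orbit}, we get
$$
\xi_{T+h}(\lambda)\equiv\sigma^h(\eta_a)\pmod\qq .
$$
The coefficients of $R$ are integral at $\qq$, because $p>n$. As $T+h\leq x$, it follows from \eqref{vanish} that
\begin{equation}
\label{div}
\gamma\equiv0\pmod\qq .
\end{equation}

\emph{Size.} The first coordinate of $\sigma^h(\eta_a)$ is $h-a/\ell$. For $i<n$, the numbers $\binom{h-a/\ell}{i}$ have absolute value $e^{O(n)}$, and by \eqref{poch} their denominators divide $\ell^{2n}$. With $\beta=-ja/\ell$, the coordinate $Y_j$ of $\sigma^h(\eta_a)$ is
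\begin{equation}
\label{coord}
\sum_{i=1}^{jh}z^{jh-i}\,\frac{(\beta+i+\frac12)_{jh-i}}{(\beta+i)_{jh-i}} .
\end{equation}
Since $-\frac12<\beta<0$, it has size $e^{O(n)}$. Put $K=2rn$. Apply \eqref{poch} to the numerators in \eqref{coord} and \eqref{pf} to the denominators. We see that \eqref{coord} becomes an algebraic integer after multiplication by
$$
(4\ell^2b)^{K}\Lambda_j,\qquad \Lambda_j={\rm lcm}\{\ell t-ja:\ 1\leq t\leq K\}.
$$

We claim that $\log\Lambda_j\ll n\log\ell$. Suppose that a prime power $q>K$ divides one of the numbers $\ell t-ja$. The complementary divisor $i$ is then less than $\ell$. Moreover $q\leq\ell K/i$, and $q$ lies in the reduced class modulo $\ell$ determined by $iq\equiv-ja$. The prime number theorem for progressions, with $\ell$ fixed and $K\to\infty$, gives
$$
\log\Lambda_j\leq(1+o(1))\Bigl(K+\sum_{i=1}^{\ell-1}\frac{\ell K}{i(\ell-1)}\Bigr)\ll n\log\ell,
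$$
as claimed.

Together with \eqref{height}, this shows that some positive integer multiple of $\gamma$ is an algebraic integer of size
$$
\exp O(d^2n+dn\log\ell)=\exp O(\ell^{-1/2+2/r}x).
$$
Its norm is a nonzero rational integer. By \eqref{div}, this norm is divisible by every $p\in\cP_a$ with $4rn<p\leq x$. The primes $p\leq4rn$ contribute $O(n)$ to the sum in the theorem, and the proof is complete.
\end{proof}

\subsection{Residue classes}
We have to discard a few classes of primes modulo $\ell$. They are counted with the P\'olya--Vinogradov inequality: the sum of a nontrivial character modulo $\ell$ over an interval has absolute value at most $\sqrt\ell\log\ell$.

\begin{lemm}
\label{prank}
Suppose that $p\nmid2\ell$ has order $f>6\sqrt\ell\log\ell$ modulo $\ell$. Then neither $J_\ell$ nor the Jacobian of the Fermat curve $x^\ell+y^\ell=1$ has a point of order $p$ over $\overline\Ff_p$. The primes of order at most $6\sqrt\ell\log\ell$ have density $O_\varepsilon(\ell^{-1/2+\varepsilon})$.
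\end{lemm}

\begin{proof}
The Fermat curve covers $C_\ell$ through $w=4^{1/\ell}xy$, $v=1-2x^\ell$. So it is enough to show that the Fermat curve has $p$-rank zero, that is, that its Cartier operator is nilpotent.

The space of regular differentials is a sum of eigenlines for $\mu_\ell^2$. They belong to distinct characters, indexed by the triples $(i_1,i_2,i_3)$ of positive integers with sum $\ell$. The Cartier operator multiplies the index by $p^{-1}$ modulo $\ell$. If it is not nilpotent, there is a triple all of whose multiples by powers of $p$, reduced modulo $\ell$, again have sum $\ell$. Each of these triples has at least two entries below $\ell/2$. Hence one of the cosets $i_j\langle p\rangle$ has at least $2f/3$ elements in the interval $(0,\ell/2)$.

On the other hand, expand the indicator function of this coset in the characters which are trivial on $\langle p\rangle$. By P\'olya--Vinogradov, the coset has at most $f/2+\sqrt\ell\log\ell$ elements in the interval. This gives $f\leq6\sqrt\ell\log\ell$, contrary to the hypothesis.

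For the last assertion, there are at most $f$ classes of order $f$, and $\ell-1$ has $O_\varepsilon(\ell^{\varepsilon/2})$ divisors.
\end{proof}

\begin{lemm}
\label{var}
Let $\ell>4r$ and let $\cG\subset\cA$ with $|\cG|\geq|\cA|/2$. For $u\in(\Z/\ell\Z)^\times$, let $\nu(u)$ be the number of $a\in\cG$ such that $uk\equiv a\pmod\ell$ for some $k\in\cA$. Then $\nu(u)\gg_r\ell$ for all but $O_r(\log^2\ell)$ classes $u$.
\end{lemm}

\begin{proof}
We have
$$
\nu(u)=\frac1{\ell-1}\sum_\chi\chi(u)\sum_{k\in\cA}\chi(k)\sum_{a\in\cG}\overline\chi(a).
$$
The mean value of $\nu$ is $\mu=|\cA||\cG|/(\ell-1)\gg_r\ell$. By orthogonality and P\'olya--Vinogradov,
$$
\sum_u(\nu(u)-\mu)^2=\frac1{\ell-1}\sum_{\chi\neq1}\Bigl|\sum_{k\in\cA}\chi(k)\Bigr|^2\,\Bigl|\sum_{a\in\cG}\chi(a)\Bigr|^2\leq|\cG|\,\ell\log^2\ell .
$$
Therefore $\nu(u)<\mu/2$ for only $O_r(\log^2\ell)$ classes.
\end{proof}

\section{Proofs}
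\label{proofs}
It remains to combine the results of \S\ref{method}.

\subsection{Proof of Theorem \ref{main}}
Choose $r\geq3$ with $2/r\leq\varepsilon$. By enlarging $c(z,\varepsilon)$, we may assume that $\ell$ is large in terms of $r$. We first prove that
\begin{equation}
\label{claim}
\text{the primes satisfying \eqref{star} have upper density }O_{z,\varepsilon}(\ell^{-1/2+\varepsilon}).
\end{equation}

Let $x$ be a large integer and let $\cG$ be the set given by Theorem \ref{aux}. Let $\mathcal W$ be the set of primes $p\leq x$ satisfying \eqref{star}, from which we remove the finitely many exceptions of Corollary \ref{crit} and the primes in the exceptional classes of Lemma \ref{var}. Each $p\in\mathcal W$ lies in $\cP_a$ for at least $\nu(p)\gg\ell$ values of $a\in\cG$. Hence
$$
\sum_{p\in\mathcal W}\log p\ \ll\ \frac1\ell\sum_{a\in\cG}\ \sum_{p\in\cP_a,\ p\leq x}\log p\ \ll\ \ell^{-1/2+\varepsilon}x .
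$$
The exceptional classes may depend on $x$, but their number is $O(\log^2\ell)$. By the prime number theorem for progressions, the sum of $\log p$ over the removed primes is $\ll x\,\ell^{-1}\log^2\ell$ for large $x$. So the sum of $\log p$ over all $p\leq x$ satisfying \eqref{star} is $\ll\ell^{-1/2+\varepsilon}x$ for every large $x$. Partial summation gives \eqref{claim}.

Now let $p$ be a Wieferich prime for $P-\infty$. By Lemma \ref{prank}, outside a set of density $O_\varepsilon(\ell^{-1/2+\varepsilon})$ we have $p\nmid n_\pp$ for every $\pp$ above $p$. For such $p$, \eqref{wief} is condition \eqref{star} with $N=n_\pp$. The theorem follows from \eqref{claim}. \qed

\subsection{Proof of Corollary \ref{hyp}}
Put $\delta=b^2-1$ and $L=\Q(\delta^{1/\ell},\delta^{1/2})$. The substitution $w=-x/\delta^{1/\ell}$, $v=y/\delta^{1/2}$ identifies the curve with $C_\ell$ over $L$. It takes $(1,b)$ to a point $P$ with $w^\ell=-1/\delta$, and this value does not depend on $\ell$.

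For all but finitely many $p$, the order $n_p$ of the group of $\Ff_p$-points of the given Jacobian divides $n_\pp$ for each $\pp\mid p$. So, with finitely many exceptions, a Wieferich prime for $(1,b)-\infty$ is a Wieferich prime for $P-\infty$. Now apply Theorem \ref{main} with $z=-1/\delta$. \qed

\subsection{Proof of Corollary \ref{fermat}}
Put $z=4b_1b_2/(b_1+b_2)^2$, which is different from $0$ and $1$. Over $L=\Q(z^{1/\ell})$, the formulas
$$
w=z^{1/\ell}xy,\qquad v=1-\frac{2b_1x^\ell}{b_1+b_2}
$$
define a morphism from the given curve to $C_\ell$. It takes $(1,1)$ to a point $P$ with $w^\ell=z$, and it takes the divisor $\ell\cdot(1,1)-H$ to $\ell(P-\infty)$.

For all but finitely many $p$, the given curve is isomorphic to the Fermat curve over $\overline\Ff_p$. By Lemma \ref{prank}, the number $n_p$ of $\Ff_p$-points of its Jacobian is prime to $p$ outside a set of density $O_\varepsilon(\ell^{-1/2+\varepsilon})$. A large Wieferich prime outside this set satisfies \eqref{star} with $N=\ell n_p$. The corollary follows from \eqref{claim}. \qed

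\subsection{Final remarks}
Theorem \ref{main} does not give density zero for any single point, although this is what one expects. It also says nothing about elliptic curves, since the bound is useful only when $\ell$ is large.

The size of $\ell$ is used in Theorem \ref{aux}, where one auxiliary polynomial serves all the points $\eta_a$. Giving it $\theta$ times more coefficients than there are equations divides its logarithmic height by about $\theta$. It also multiplies the degree of $\Delta$ by $\theta$, but the zeros of $\Delta$ are shared among $\gg\ell$ orbits. The two costs are roughly $x/\theta$ and $\theta x/\ell$, and balancing them gives the exponent $\frac12$.

It would be interesting to treat divisors supported above several values of $z$. Theorem \ref{frob} then gives only one linear relation between the corresponding sums for each $k$. This no longer determines a point such as $\eta_a$ modulo $p$.

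\end{document}
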